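# A proof of Nussbaum's $2^n$ conjecture for sup-norm nonexpansive maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every periodic point of a sup-norm nonexpansive map on a subset of $\mathbb R^n$ has minimal period at most $2^n$. This bound is optimal and was conjectured by Nussbaum in 1990. The best previous bound was of order $3^n/\sqrt n$. More generally, a bounded subset of $\ell_\infty^n$ with a transitive abelian group of isometries has at most $2^n$ points. We also determine the possible limit dynamics of bounded orbits of arbitrary commutative semigroups of sup-norm nonexpansive maps, without any time regularity.

## 1. Introduction

Throughout, $\|u\|=\max_i|u_i|$ on $\mathbb R^n$. A map $f\colon D\to D$ with $D\subseteq\mathbb R^n$ is *nonexpansive* if $\|f(u)-f(v)\|\le\|u-v\|$ for all $u,v\in D$. Such maps are central to nonlinear Perron–Frobenius theory [9].

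### Previous results

Every bounded orbit of a nonexpansive map on a closed set converges to a periodic orbit. This goes back to Weller [18], and to Akcoglu and Krengel [1] for the $\ell_1$-norm. Bounds on the period depending only on $n$ were given by Sine [17], Nussbaum [16], Blokhuis and Wilbrink [3], and Martus [15], whose bound is $n!\,2^n$.

Nussbaum [16, p. 525] conjectured that the optimal bound is $2^n$; see also [9, Conjecture 4.2.2]. A stronger form asserts that a finite subset of $(\mathbb R^n,\|\cdot\|)$ with a transitive abelian group of isometries has at most $2^n$ points; see [14, 11]. To my knowledge, the best previous results are the following (see [2, 12] for the history).

- Lyons and Nussbaum [14] proved the conjecture for $n\le3$.
- Lemmens and Scheutzow [10] proved the general bound $\max_k 2^k\binom nk$, which is of order $3^n/\sqrt n$.
- Lemmens, Scheutzow and Sparrow [11] proved special cases of the stronger form.
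- Lins [12] proved the conjecture for real analytic maps on $\mathbb R^n$.

### New results

We prove both forms of the conjecture in every dimension.

**Theorem 1.** *Let $D\subseteq\mathbb R^n$ and let $f\colon D\to D$ be nonexpansive. Every periodic point of $f$ has minimal period at most $2^n$. If $x\in D$ has bounded orbit, then $\lim_{k\to\infty}f^{kp}(x)$ exists in $\mathbb R^n$ for some $p\in\{1,\dots,2^n\}$. Every $p\in\{1,\dots,2^n\}$ occurs as a minimal period, even with $D=\mathbb R^n$.*

**Theorem 2.** *Let $X\subseteq\mathbb R^n$ be bounded. If an abelian group of isometries of the metric space $X$ acts transitively on $X$, then $|X|\le2^n$.*

The isometries need not extend to isometries of $\mathbb R^n$. Commutativity is essential: the orbit of $(1,2,\dots,n)$ under signed permutations has $n!\,2^n$ points.

Both theorems follow from a statement about semigroups. Let $(S,+)$ be a commutative monoid, directed by declaring $s\ge r$ if $s\in r+S$. A *nonexpansive action* of $S$ on $D$ is a family of nonexpansive maps $T_s\colon D\to D$ with $T_0=\mathrm{id}$ and $T_{s+t}=T_sT_t$. No regularity in $s$ is assumed.

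**Theorem 3.** *Let $(T_s)_{s\in S}$ be a nonexpansive action on $D\subseteq\mathbb R^n$, and let $x\in D$ have bounded orbit. Then there are an abelian group $G$ with $|G|\le2^n$, a surjective homomorphism $\chi\colon S\to G$, and an injection $F\colon G\to\mathbb R^n$ such that*
$$\lim_{s\in S}\|T_sx-F(\chi(s))\|=0 .$$
*The set of cluster points of the net $(T_sx)_{s\in S}$ in $\mathbb R^n$ is $F(G)$. Conversely, every homomorphism of $S$ onto an abelian group of order at most $2^n$ arises in this way.*

### Method and credit

To reduce Theorem 3 to a bound on groups, we adapt a construction that Dobrick and Glück [5] use for linear semigroups, building on Glück and Haase [6]. One forms the *semigroup at infinity* $\bigcap_r\overline{\{T_s:s\ge r\}}$ in a uniform topology. One shows that it is a compact group carrying all the asymptotics. It then remains to show that this group is small. Section 5 carries out the construction for nonlinear maps. For a single map or a continuous flow, the appearance of such a group is classical [4, 16].

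In [5] the group is controlled by spectral theory, which is unavailable here. Our bound on the group rests on two new arguments.

1. A perturbation reduces the problem to invariant metrics with an additional sign symmetry (Section 3).
2. Given that symmetry, we assign to the group elements pairwise disjoint random subsets of $\{-,+\}^n$, each of expected size at least one (Section 4).

The coordinate orders and maximal additive chains of Section 2 are standard tools for this problem [14, 10]. The perturbation is motivated by moving an orbit inside its injective hull [8], although the proof does not use that theory. The counting combines a random ordering, in the spirit of Lubell [13], with Harris's inequality [7].

## 2. Configurations

A *configuration in $\mathbb R^n$* is a pair $(G,F)$, where $G$ is an abelian group and $F=(F_1,\dots,F_n)\colon G\to\mathbb R^n$ is an injection such that
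$$\|F(y)-F(x)\|=\ell(y-x)\qquad(x,y\in G)$$
for some function $\ell$. Then $\ell$ is even, subadditive, and vanishes only at $0$. The configuration is *compact* if $F(G)$ is compact. Sections 2–4 prove the following.

**Theorem 4.** *Every compact configuration in $\mathbb R^n$ satisfies $|G|\le2^n$.*

Call a tuple $(a_1,\dots,a_m)$ in $G$ *additive* if $\ell(a_1+\dots+a_m)=\ell(a_1)+\dots+\ell(a_m)$. Zero entries are allowed. Additivity is preserved by negating all entries and, since $G$ is abelian, by permuting them. From
$$\ell(a+b+c)\le\ell(a+b)+\ell(c)\le\ell(a)+\ell(b)+\ell(c)$$
we obtain:

**(A)** The triple $(a,b,c)$ is additive if and only if both $(a,b)$ and $(a+b,c)$ are additive.

For $i\in\{1,\dots,n\}$ define
$$x\le_i y\quad\Longleftrightarrow\quad F_i(y)-F_i(x)=\ell(y-x).$$
These relations have two basic properties.

**(O1)** For all $x,y$ there is an $i$ with $x\le_i y$ or $y\le_i x$.

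**(O2)** We have $x\le_i y\le_i z$ if and only if $x\le_i z$ and $(y-x,z-y)$ is additive.

Property (O1) holds because the sup-norm is attained in some coordinate. For (O2), suppose first that $x\le_i y\le_i z$. Then
$$\ell(z-x)\ge F_i(z)-F_i(x)=\ell(y-x)+\ell(z-y)\ge\ell(z-x),$$
so equality holds throughout. Conversely, suppose that $x\le_i z$ and the pair is additive. Then the inequalities $F_i(y)-F_i(x)\le\ell(y-x)$ and $F_i(z)-F_i(y)\le\ell(z-y)$ sum to an equality, so both are equalities.

In particular, each $\le_i$ is a partial order. We write $<_i$ for the strict order, and speak of $i$-comparable, $i$-minimal and $i$-maximal elements. Put
$$I(x)=\{i:\ y<_i x<_i z\text{ for some }y,z\},\tag{1}$$
and, for $x\ne y$,
$$N(x,y)=\{j\notin I(x):\ x\text{ and }y\text{ are }j\text{-comparable}\}.\tag{2}$$
Note that $N(x,y)$ and $N(y,x)$ may differ.

Call $s\in G$ *terminal* if $(s,b)$ is additive only for $b=0$. If $s$ is terminal, so is $-s$.

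**Lemma 5.** *Let $(G,F)$ be a compact configuration.*

*(a) For each $g\in G$ there is $e\in G$ such that $(g,e)$ is additive and $g+e$ is terminal.*

*(b) $N(x,y)\neq\emptyset$ whenever $x\ne y$.*

*(c) If $g,k\ne0$ and $(g,k)$ is additive, then $N(x,x+g)\cap N(x,x+k)\ne\emptyset$ for every $x$.*

*(d) $G$ is finite.*

*Proof.* (a) The set $Z=\{s:\ell(s)=\ell(g)+\ell(s-g)\}$ contains $g$ and is compact for the metric $\ell(y-x)$. Choose $s\in Z$ with $\ell(s)$ maximal, and put $e=s-g$. If $(s,b)$ is additive, then by (A) so are $(g,e,b)$ and $(g,e+b)$. Thus $s+b\in Z$ and $\ell(s+b)=\ell(s)+\ell(b)$. Maximality gives $b=0$.

(b), (c) Let $(g,k)$ be additive with $g\neq0$, allowing $k=0$. By (a) and (A), there is $e$ such that $(g,k,e)$ is additive and $s=g+k+e$ is terminal. By (O1), the points $x$ and $x+s$ are $j$-comparable for some $j$. Replacing $F_j$ by $-F_j$ reverses $\le_j$ and changes neither (1) nor (2). So we may assume $x\le_j x+s$.

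The pairs $(g,s-g)$ and $(k,s-k)$ are additive by (A). Hence (O2) gives $x\le_j x+g$ and $x\le_j x+k$. If $w\le_j x$, then $(x-w,s)$ is additive by (O2), so $w=x$. Thus $x$ is $j$-minimal, and $j\notin I(x)$. Taking $g=y-x$ and $k=0$ proves (b). Taking $k\ne0$ proves (c).

(d) Let $x\ne y$ and $j\in N(x,y)$. If $x<_j y$, then $x$ is $j$-minimal and $y$ is not. If $y<_j x$, then $x$ is $j$-maximal and $y$ is not. So an element is determined by the set of orders in which it is minimal and the set in which it is maximal. Hence $|G|\le4^n$. $\square$

## 3. Perturbing to a sign-symmetric configuration

Call a configuration *sign-symmetric* if, for all $g,k\in G$,
$$(g,k)\text{ additive}\quad\Longrightarrow\quad(g,-k)\text{ additive}.$$

**Proposition 6.** *If a finite abelian group admits a configuration in $\mathbb R^n$, then it admits a sign-symmetric configuration in $\mathbb R^n$.*

*Proof.* Among all configurations in $\mathbb R^n$ on the given group $G$, choose $(G,F)$ with the fewest additive pairs. Suppose that $(g,k)$ is additive and $(g,-k)$ is not. Then $g,k\neq0$. We construct a configuration with fewer additive pairs.

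**Step 1: a maximal set of compatible directions.** Call $a,b\in G\setminus\{0\}$ *opposite* if $(a,-b)$ is additive. This relation is symmetric, and no element is opposite to itself. By (O1) and (O2), for every $x\in G$,
$$a,b\text{ are opposite}\iff\text{for some }i,\quad x+a<_i x<_i x+b\ \text{ or }\ x+b<_i x<_i x+a.\tag{3}$$

The elements $g$ and $k$, which may be equal, are not opposite. Choose an inclusion-maximal set $K\subseteq G\setminus\{0\}$ that contains $g$ and $k$ and has no two opposite elements. It has three properties.

- **(K1)** Every nonzero element outside $K$ is opposite to an element of $K$. This is maximality.
- **(K2)** Every nonzero terminal element lies in $K$, since it is opposite to nothing.
- **(K3)** If $a\in K$ and $(a,b)$ is additive, then $a+b\in K$.

To prove (K3), note that $a+b\ne0$ because $\ell(a+b)\ge\ell(a)>0$. If $a+b\notin K$, then it is opposite to some $c\in K$. By (A), the triple $(a,b,-c)$ is then additive, and hence so is $(a,-c)$. This makes $a$ and $c$ opposite, a contradiction.

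**Step 2: the velocity field.** Define $\tau=(\tau_1,\dots,\tau_n)\colon G\to\{-1,0,1\}^n$ by
$$\tau_i(x)=\begin{cases}+1&\text{if }x<_i x+a\text{ for some }a\in K,\\-1&\text{if }x+a<_i x\text{ for some }a\in K,\\0&\text{otherwise.}\end{cases}$$
By (3), the first two cases exclude each other. We claim that
$$u<_i v\quad\Longrightarrow\quad\tau_i(v)\le\tau_i(u).\tag{4}$$

Let $u<_i v$. Suppose $\tau_i(v)=1$, so that $u<_i v<_i v+a$ for some $a\in K$. By (O2), the pair $(a,v-u)$ is additive, so $a'=a+v-u\in K$ by (K3). Since $u<_i v+a=u+a'$, we get $\tau_i(u)=1$.

Suppose next that $\tau_i(u)=-1$, so that $u+a<_i u<_i v$ for some $a\in K$. Then $(a,u-v)$ is additive, so $a'=a+u-v\in K$. Since $v+a'=u+a<_i v$, we get $\tau_i(v)=-1$.

As $\tau_i$ takes values in $\{-1,0,1\}$, these two implications prove (4).

**Step 3: the change of distances is translation invariant.** Put
$$\delta(h)=\begin{cases}2&\text{if }h\in K\text{ and }-h\in K,\\0&\text{otherwise.}\end{cases}$$
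Fix $x\ne y$ and let $h=y-x$. Let $C$ be the nonempty set of $i$ for which $x$ and $y$ are $i$-comparable. For $i\in C$, put
$$v_i=\operatorname{sgn}\big(F_i(y)-F_i(x)\big)\cdot\big(\tau_i(y)-\tau_i(x)\big).$$
We claim that
$$\max_{i\in C}v_i=-\delta(h).\tag{5}$$

Suppose first that $h,-h\in K$. For every $i\in C$, the function $\tau_i$ equals $+1$ at the $\le_i$-smaller of $x,y$ and $-1$ at the larger. So $v_i=-2$ for all $i\in C$.

Otherwise we may assume $h\notin K$, since both sides of (5) are symmetric in $x$ and $y$. By (4), $v_i\le0$ for all $i\in C$. By (K1), $h$ is opposite to some $a\in K$. By (3), there is an $i$ with
$$x+a<_i x<_i y\qquad\text{or}\qquad y<_i x<_i x+a.$$
In the first case $\tau_i(x)=-1$, and (4) gives $\tau_i(y)=-1$. In the second case $\tau_i(x)=1$, and (4) gives $\tau_i(y)=1$. In both cases $i\in C$ and $v_i=0$. This proves (5).

Now let $F^\varepsilon=F+\varepsilon\tau$ with $\varepsilon>0$ small. For $i\in C$ we have
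$$|F_i^\varepsilon(y)-F_i^\varepsilon(x)|=\ell(h)+\varepsilon v_i.$$
For $i\notin C$ we have $|F_i(y)-F_i(x)|<\ell(h)$, so these coordinates do not attain the perturbed norm when $\varepsilon$ is small. Since $G$ is finite, (5) shows that for all sufficiently small $\varepsilon>0$ and all $x\ne y$,
$$\|F^\varepsilon(y)-F^\varepsilon(x)\|=\ell(y-x)-\varepsilon\,\delta(y-x)>0.$$
Thus $(G,F^\varepsilon)$ is a configuration in $\mathbb R^n$ with length function $\ell^\varepsilon=\ell-\varepsilon\delta$.

**Step 4: an additive pair disappears.** For small $\varepsilon$, all strict triangle inequalities for $\ell$ remain strict for $\ell^\varepsilon$. So no new additive pair is created.

By Lemma 5(a) and (A), choose $e$ such that $(g,k,e)$ is additive and $s=g+k+e$ is terminal, both with respect to $\ell$. Then $(k,e)$ and $(g,k+e)$ are additive for $\ell$. In particular, $k+e$ and $s$ are nonzero. Moreover:

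- $\pm s\in K$ by (K2), so $\delta(s)=2$;
- $-g$ is opposite to $k\in K$, so $-g\notin K$ and $\delta(g)=0$;
- $-(k+e)$ is opposite to $g\in K$, so $-(k+e)\notin K$ and $\delta(k+e)=0$.

Therefore
$$\ell^\varepsilon(s)=\ell(s)-2\varepsilon<\ell(g)+\ell(k+e)=\ell^\varepsilon(g)+\ell^\varepsilon(k+e).$$
The pair $(g,k+e)$ is additive for $\ell$ but not for $\ell^\varepsilon$. This contradicts the choice of $F$. $\square$

## 4. A random packing of the cube

We use the following form of Harris's inequality [7].

**Harris's inequality.** *Let $U$ be uniformly distributed on $[0,1]^n$. If $\varphi_1,\dots,\varphi_m\colon[0,1]^n\to[0,\infty)$ are bounded, Borel, and nondecreasing in every coordinate, then*
$$\mathbb E\prod_r\varphi_r(U)\ge\prod_r\mathbb E\,\varphi_r(U).$$

For two functions of one variable, this follows by integrating $(\varphi_1(u)-\varphi_1(v))(\varphi_2(u)-\varphi_2(v))\ge0$. Integrating out one variable at a time gives the case of two functions of $n$ variables. Induction on $m$ gives the general case.

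The next statement involves neither groups nor metrics.

**Proposition 7.** *Let $\le_1,\dots,\le_n$ be partial orders on a finite set $X$, and define $I(x)$ and $N(x,y)$ by (1) and (2). Suppose that*

*(i) $N(x,y)\ne\emptyset$ whenever $x\neq y$;*

*(ii) $N(x,y)\cap N(x,z)\ne\emptyset$ whenever $y<_i x<_i z$ for some $i$.*

*Then $|X|\le2^n$.*

*Proof.* Let $t=(t_1,\dots,t_n)$ be uniformly distributed on $[0,1]^n$. For $x\in X$ and $i\in I(x)$, define the events
$$E_i^-(x)=\{t:\text{ there is }y<_i x\text{ with }t_i<t_j\text{ for all }j\in N(x,y)\},$$
$$E_i^+(x)=\{t:\text{ there is }z>_i x\text{ with }t_i<t_j\text{ for all }j\in N(x,z)\}.$$
For each $i\in\{1,\dots,n\}$, define a random subset of $\{-,+\}$ by
$$B_i(x)=\begin{cases}\{-\}&\text{if }x\text{ is }i\text{-minimal},\\ \{+\}&\text{if }x\text{ is }i\text{-maximal but not }i\text{-minimal},\\ \{\sigma\in\{-,+\}:t\notin E_i^\sigma(x)\}&\text{if }i\in I(x).\end{cases}$$
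Exactly one of the three cases applies. Put $B(x)=\prod_{i=1}^nB_i(x)\subseteq\{-,+\}^n$. This set may be empty.

**Step 1: almost surely, the sets $B(x)$ are pairwise disjoint.** Assume that $t_1,\dots,t_n$ are distinct, and let $x\ne y$. Choose $i\in N(x,y)\cup N(y,x)$ with $t_i$ minimal. This is possible by (i). Exchanging $x$ and $y$ if necessary, assume $i\in N(y,x)$. Then $x$ and $y$ are $i$-comparable, and $i\notin I(y)$.

Let $\sigma$ be $-$ if $y<_i x$, and $+$ if $y>_i x$. Then $B_i(y)=\{\sigma\}$. There are two cases.

- If $i\notin I(x)$, then $B_i(x)=\{-\sigma\}$.
- If $i\in I(x)$, then $i\notin N(x,y)$. By the choice of $i$, we have $t_i<t_j$ for all $j\in N(x,y)$. Hence $t\in E_i^\sigma(x)$, so $\sigma\notin B_i(x)$.

In both cases $B(x)\cap B(y)=\emptyset$.

**Step 2: $\mathbb E|B_i(x)|\ge1$ for $i\in I(x)$.** Write $\bar t=(1-t_1,\dots,1-t_n)$. Suppose that $t\in E_i^-(x)$ with witness $y$, and that $\bar t\in E_i^+(x)$ with witness $z$. Then $y<_i x<_i z$, so (ii) provides $j\in N(x,y)\cap N(x,z)$. This gives both $t_i<t_j$ and $1-t_i<1-t_j$, which is impossible.

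Since $\bar t$ has the same distribution as $t$, it follows that
$$\mathbb P(E_i^-(x))+\mathbb P(E_i^+(x))\le1.$$
As $|B_i(x)|=2-\mathbf 1_{E_i^-(x)}-\mathbf 1_{E_i^+(x)}$, the claim follows.

**Step 3: $\mathbb E|B(x)|\ge1$.** Fix $x$. Put $U_j=t_j$ for $j\in I(x)$, and $U_j=1-t_j$ for $j\notin I(x)$. Then $U$ is uniform on $[0,1]^n$.

Each set $N(x,y)$ is disjoint from $I(x)$. So every condition $t_i<t_j$ in the definition of $E_i^\pm(x)$ reads $U_i+U_j<1$. Hence, for $i\in I(x)$, the size $|B_i(x)|$ is a nonnegative function of $U$ that is nondecreasing in every coordinate. Harris's inequality and Step 2 give
$$\mathbb E|B(x)|=\mathbb E\prod_{i\in I(x)}|B_i(x)|\ \ge\prod_{i\in I(x)}\mathbb E|B_i(x)|\ \ge1,$$
where an empty product equals $1$.

Combining Steps 1 and 3,
$$|X|\le\mathbb E\sum_{x\in X}|B(x)|\le2^n.\qquad\square$$

**Proof of Theorem 4.** By Lemma 5(d), $G$ is finite. By Proposition 6, we may assume that the configuration is sign-symmetric. We apply Proposition 7 to the orders $\le_i$ on $G$.

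Condition (i) is Lemma 5(b). For (ii), let $y<_i x<_i z$. By (O2), the pair $(z-x,x-y)$ is additive. By sign symmetry, so is $(z-x,y-x)$. Lemma 5(c) now gives $N(x,z)\cap N(x,y)\ne\emptyset$. Hence $|G|\le2^n$. $\square$

## 5. The semigroup at infinity

**Proof of Theorem 3.** Let $Y$ be the closure in $\mathbb R^n$ of the orbit $\{T_sx:s\in S\}$. It is compact. The restriction of each $T_s$ to the orbit extends uniquely to a nonexpansive self-map of $Y$, again denoted $T_s$. The semigroup law persists by continuity.

By the Arzelà–Ascoli theorem, the nonexpansive self-maps of $Y$ form a compact space under the metric $\rho(A,B)=\max_{y\in Y}\|Ay-By\|$. Composition is jointly continuous, because
$$\rho(AB,A'B')\le\rho(A,A')+\rho(B,B').\tag{6}$$
Thus $\mathcal T=\overline{\{T_s:s\in S\}}$ is a compact commutative monoid. As in [5], define the semigroup at infinity
$$\mathcal G=\bigcap_{r\in S}\overline{\{T_s:s\ge r\}}=\bigcap_{r\in S}T_r\mathcal T.$$
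This is a downward directed intersection of nonempty compact sets, so it is nonempty and compact. Also $\mathcal T\mathcal G\subseteq\mathcal G$.

**Step 1: $\mathcal G$ is an abelian group.** Let $B\in\mathcal G$ and $s\in S$. The sets $\{C\in T_r\mathcal T:T_sC=B\}$, for $r\in S$, are compact and downward directed. They are nonempty because $B\in T_{s+r}\mathcal T$. So $T_sC=B$ for some $C\in\mathcal G$.

Now let $A\in\mathcal G$, and write $A=\lim_mT_{s_m}$. Choose $C_m\in\mathcal G$ with $T_{s_m}C_m=B$. A subsequential limit $C\in\mathcal G$ satisfies $AC=B$. A nonempty commutative semigroup in which every equation $AC=B$ is solvable is a group. Let $P$ be its identity.

**Step 2: $\mathcal G$ carries the asymptotics.** The map $\chi(s)=T_sP$ is a homomorphism $S\to\mathcal G$. Its image is dense in $\mathcal TP=\mathcal G$. For $s\ge r$, inequality (6) gives
$$\rho(T_s,T_sP)\le\rho(T_r,T_rP)\le\rho(T_r,P)+\rho(PP,T_rP)\le2\rho(T_r,P).$$
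Since $P\in\mathcal T$, the right side can be made arbitrarily small by the choice of $r$. Hence
$$\lim_{s\in S}\rho(T_s,\chi(s))=0.\tag{7}$$

**Step 3: $|\mathcal G|\le2^n$.** Define $F\colon\mathcal G\to\mathbb R^n$ by $F(A)=Ax$. This map is continuous, so its image is compact. If $Ax=Bx$, then $AT_sx=T_sAx=T_sBx=BT_sx$ for all $s$, so $A=B$ on $Y$. Thus $F$ is injective.

For $A,B,C\in\mathcal G$, with inverses taken in $\mathcal G$, nonexpansiveness gives
$$\|Ax-Bx\|\ge\|CAx-CBx\|\ge\|C^{-1}CAx-C^{-1}CBx\|=\|Ax-Bx\|.$$
So $\|F(A)-F(B)\|$ depends only on $AB^{-1}$. Therefore $(\mathcal G,F)$ is a compact configuration, and Theorem 4 gives $|\mathcal G|\le2^n$.

Take $G=\mathcal G$, now written additively. Since $G$ is finite and $\chi$ has dense image, $\chi$ is onto. Evaluating (7) at $x$ gives the asserted limit. For every $r$ we have $\chi(r+S)=\chi(r)+G=G$. So the cluster points of $(T_sx)_{s\in S}$ are exactly the points of $F(G)$.

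**Step 4: the converse.** Let $\chi\colon S\to G$ be a homomorphism onto an abelian group with $|G|\le2^n$. Choose an injection $F\colon G\to\{0,1\}^n$. On $D=F(G)$, define $T_sF(g)=F(g+\chi(s))$. Distinct points of $D$ have distance $1$, so each $T_s$ is an isometry. For $x=F(0)$ we have $T_sx=F(\chi(s))$. $\square$

**Proof of Theorem 1.** Apply Theorem 3 with $S=\mathbb N_0$ and $T_k=f^k$, and put $p=|G|\le2^n$. Then $\chi(kp)=0$, so $f^{kp}(x)\to F(0)$. If $x$ is periodic, its orbit equals its set of cluster points $F(G)$. Its minimal period is therefore $p$.

Given $1\le p\le2^n$, let $f$ cyclically permute a set $V$ of $p$ points of $\{0,1\}^n$. This is an isometry of $V$. The functions
$$\tilde f_i(u)=\min_{v\in V}\big(f_i(v)+\|u-v\|\big)\qquad(u\in\mathbb R^n)$$
are $1$-Lipschitz and agree with $f_i$ on $V$. So $\tilde f$ is a nonexpansive self-map of $\mathbb R^n$ with a point of minimal period $p$. $\square$

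**Proof of Theorem 2.** Apply Theorem 3 with $S$ the given group and any $x\in X$. Every tail $r+S$ equals $S$, so every point of $X$ is a cluster point of $(T_sx)_{s\in S}$. Hence $|X|\le|G|\le2^n$. $\square$

## 6. Consequences

Theorem 3 identifies exactly which time monoids force convergence in a given dimension.

**Corollary 8.** *For a commutative monoid $S$ and $n\ge1$, the following are equivalent.*

*(a) Every bounded orbit of every nonexpansive action of $S$ on a subset of $\mathbb R^n$ converges in $\mathbb R^n$.*

*(b) There is no homomorphism of $S$ onto $\mathbb Z/p\mathbb Z$ for any prime $p\le2^n$.*

*Proof.* In Theorem 3, the orbit converges if and only if $G$ is trivial. A nontrivial abelian group of order at most $2^n$ has a quotient of prime order $p\le2^n$, so (b) implies (a). The converse part of Theorem 3 shows that (a) implies (b). $\square$

Condition (b) holds for all $n$ if $S$ is *essentially divisible* in the sense of [5, 6]. This means that for all $s\in S$ and $m\ge1$ there are $t_1,t_2\in S$ with $mt_1=s+mt_2$. Taking $m=p$ shows that every homomorphism to $\mathbb Z/p\mathbb Z$ vanishes. In particular, bounded orbits converge for $S=[0,\infty)$, without continuity or measurability in time.

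The bound also transfers to other metrics of nonlinear Perron–Frobenius theory.

**Corollary 9.** *Let $M$ be either*

*(a) a finite-dimensional real normed space whose unit ball is a polytope with $2m$ facets, or*

*(b) the interior of a pointed polyhedral cone with $m$ facets, equipped with Thompson's metric.*

*Then every periodic point of a nonexpansive self-map of a subset of $M$ has minimal period at most $2^m$. In (b), the bound is attained for the cone $\mathbb R^m_+$.*

*Proof.* In (a), the norm is $\max_{i\le m}|\psi_i(u)|$ for linear functionals $\psi_i$. So $u\mapsto(\psi_i(u))_i$ is an isometric embedding into $(\mathbb R^m,\|\cdot\|)$.

In (b), write the cone as $\{u:\psi_i(u)\ge0\text{ for }i\le m\}$. Thompson's metric is $\max_i|\log\psi_i(u)-\log\psi_i(v)|$. So $u\mapsto(\log\psi_i(u))_i$ is an isometric embedding into $(\mathbb R^m,\|\cdot\|)$, and it is onto when the cone is $\mathbb R^m_+$.

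In both cases Theorem 1 applies. $\square$
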